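\documentclass[11pt, reqno]{article}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\nm}[1]{[\![#1]\!]}

\title{A Gaussian approach to the $C^{p'}$ conjecture, uniformly in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Weak solutions of
$$-\dv\left(|Du|^{p-2}Du\right)=f\in L^\infty,\qquad p>2,$$
are conjectured to be of class $C^{1,\frac1{p-1}}$. Near $p=2$, and in dimension $n\ge3$, this has been proved only on intervals that are not explicit and depend on $n$. We prove it in every dimension for
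$$2<p\le \frac{17}{8}.$$
We also prove it for the $p$-Laplace system, with any number of variables and components, on a smaller explicit interval. The optimal spatial regularity of $p$-caloric functions follows in the scalar range. The proofs expand entire solutions in Hermite polynomials at every scale.

\bigskip

\noindent{\bf Keywords:} $p$-Laplacian; sharp gradient regularity; Liouville theorem; Hermite expansion; degenerate parabolic equations.
\end{abstract}

\section{Introduction}

Sharp estimates for an inhomogeneous degenerate equation can only go as far as the regularity of its homogeneous counterpart allows. Teixeira and Urbano \cite{TU} found the H\"older exponent of solutions to $u_t-\Delta_pu=f\in L^{q,r}$ below the Lipschitz threshold, where the classical gradient bound for $p$-caloric functions is enough. Above that threshold one needs a numerical lower bound for the H\"older exponent of the gradient. The classical theory \cite{Uh,DiB,To} gives no useful one, even for stationary solutions.

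The central question here is the $C^{p'}$ conjecture. It states that, for $p>2$, weak solutions of
\begin{equation}\label{eq}
-\Delta_pu:=-\dv\left(|Du|^{p-2}Du\right)=f
\end{equation}
with bounded $f$ are locally of class $C^{1,\frac1{p-1}}$, like the radial solution $|x|^{p/(p-1)}$. Ara\'ujo, Teixeira and Urbano proved it in the plane \cite{ATU1}. They also reduced it, in any dimension, to an estimate for $p$-harmonic functions with an exponent larger than $1/(p-1)$ \cite{ATU2}. The two statements are in fact equivalent \cite{MWZ2}.

For $n\ge3$, the conjecture holds under axial symmetry \cite{Oh1} and for $p\ge p_0(n)$ \cite{MWZ1}. The closest results to ours concern $p$ near $2$, a regime proposed for study in the last section of \cite{TU} and considered in \cite{PRS}. Lee and Lee \cite{LL} proved the conjecture for $2<p<2+\eps_n$. Oh \cite{Oh2} then showed that, on an interval of the same kind, the optimal exponent for $p$-harmonic functions is the planar one of Iwaniec and Manfredi \cite{IM}. These intervals come from compactness arguments. They are not explicit, and could shrink to nothing as $n\to\infty$. In particular, these results do not give a single $p>2$ for which the conjecture holds in all dimensions.

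We show that, for every $n\ge2$ and $2<p\le17/8$, $p$-harmonic functions are locally of class $C^{1,\alpha_p}$, with
\begin{equation}\label{alpha}
\alpha_p:=1-\frac78(p-2)>\frac1{p-1}.
\end{equation}
Consequently, solutions of \eqref{eq} with $f\in L^q$, $n<q\le\infty$, are locally of class $C^{1,\alpha}$ with the sharp exponent
$$\alpha=\frac{1}{p-1}\left(1-\frac nq\right).$$
The case $q=\infty$ is the conjecture. We obtain the same conclusion for the $p$-Laplace system when $2<p\le2.002$, whatever the number of variables and components. To our knowledge, the conjectured estimate was not known for the system for any $p>2$. For the evolution equation, we deduce that $p$-caloric functions are of class $C^{1,\frac1{p-1}}$ in space when $2<p\le 17/8$, which is optimal.

These results fall short of the full conjecture, which we do not prove. Nor is the exponent \eqref{alpha} optimal for the homogeneous equation. Its linear loss in $p-2$ is of the right order, since the planar exponent of \cite{IM} equals $1-\frac12(p-2)+O((p-2)^2)$.

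The main step is a Liouville theorem. As in \cite{LL,Oh2}, we follow the quadratic part of a solution across scales, and we take from \cite{Oh2} the idea of measuring it by the difference of its extreme eigenvalues. We replace spherical harmonics and compactness by the Hermite expansion, in which every constant can be computed and none depends on $n$. The modes of degree at least three are controlled in $L^2$. The quadratic mode is controlled by duality between $L^\infty$ and $L^1$, and this step yields the factor $2/\pi$. The conjecture requires a factor smaller than $1$, and the margin between the two absorbs the higher modes.

\section{Preliminary tools}

Let $n\ge2$ and $N\ge1$. We treat maps with values in $\R^N$, so that $N=1$ is the scalar equation. Matrices and tensors carry the Euclidean norm. Throughout,
$$\eps:=p-2>0.$$

\begin{definition}
A map $u\in W^{1,p}_{\rm loc}(U;\R^N)$ is a weak solution of \eqref{eq} in the open set $U\subset\R^n$ if
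$$\int_U|Du|^{p-2}Du:D\varphi\,dx=\int_Uf\cdot\varphi\,dx\qquad\text{for all }\varphi\in C_c^\infty(U;\R^N).$$
If $f=0$, we call $u$ $p$-harmonic.
\end{definition}

The following estimate is classical \cite{Uh,DiB,To}. For systems with a source, it follows from the H\"older estimates in \cite{DKS}, after writing $f$ as the divergence of the gradient of its Newtonian potential.

\begin{lemma}\label{classical}
Let $n<q\le\infty$. There are $\eta\in(0,1)$ and $C$, depending only on $n,N,p,q$, such that weak solutions of \eqref{eq} in $B_1$ satisfy
$$\|Du\|_{C^{0,\eta}(B_{1/2})}\le C\left(\|Du\|_{L^p(B_1)}+\|f\|_{L^q(B_1)}^{1/(p-1)}\right).$$
Moreover, a $p$-harmonic map is smooth where its gradient does not vanish.
\end{lemma}

Let $\mathbb S$ be the space of symmetric bilinear maps $\R^n\times\R^n\to\R^N$. For $A\in\mathbb S$ and an $N\times n$ matrix $\Theta$ with $|\Theta|=1$, define $T_\Theta A\in\R^N$ by
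$$(T_\Theta A)^\mu=\sum_{i,j,\kappa}\Theta^\mu_i\,\Theta^\kappa_j\,A^\kappa_{ij}.$$
The Cauchy--Schwarz inequality gives $|T_\Theta A|\le|A|$. When $N=1$, $\Theta$ is a unit vector and $T_\Theta A=\Theta\cdot A\Theta$.

The next lemma is a standard consequence of the Cordes condition (cf.\ \cite{MW}).

\begin{lemma}\label{cordes}
Let $2<p<3$ and let $h$ be $p$-harmonic in $\R^n$. Then $h\in W^{2,2}_{\rm loc}$ and
\begin{equation}\label{hess}
\int_{B_R}|D^2h|^2\,dx\le CR^{n-2}\sup_{B_{2R}}|Dh|^2\qquad\text{for all }R>0.
\end{equation}
Furthermore, there is a measurable field $\Theta$, with $|\Theta|=1$, such that
\begin{equation}\label{nondiv}
\Delta h=-\eps F\quad\text{a.e.},\qquad\text{where }F:=T_\Theta D^2h.
\end{equation}
\end{lemma}

\begin{proof}
For $\delta>0$, let $v$ minimize $\int_{B_{2R}}(\delta+|Dv|^2)^{p/2}$ with the boundary values of $h$. Then $v$ is smooth in $B_{2R}$, and $v\to h$ in $W^{1,p}(B_{2R})$ as $\delta\to0$. Its Euler--Lagrange equation gives $|\Delta v|\le\eps|D^2v|$. For a cutoff function $\zeta$, two integrations by parts give
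$$(1-\eps^2)\int\zeta^2|D^2v|^2\le\int\zeta^2\left(|D^2v|^2-|\Delta v|^2\right)\le C\int\zeta|D\zeta|\,|Dv|\,|D^2v|.$$
Young's inequality and the limit $\delta\to0$ prove \eqref{hess}.

Where $Dh\ne0$, put $\Theta=Dh/|Dh|$. There \eqref{nondiv} is the equation written in nondivergence form. On $\{Dh=0\}$ we have $D^2h=0$ almost everywhere, so any fixed $\Theta$ will do.
\end{proof}

We also need some facts about the standard Gaussian measure $\gamma$ on $\R^n$ (see \cite{Bo}). We write $\|\cdot\|$ for the norm of $L^2(\gamma)$. Let $P_k$ be the orthogonal projection onto the span of the Hermite polynomials of degree $k$, acting on each component, and let $P_{\ge3}=\sum_{k\ge3}P_k$. Put
$$\mathcal Mv:=D^2P_2v=\int v(x)\,(x\otimes x-I)\,d\gamma(x)\in\mathbb S.$$
Both $\mathcal M$ and $P_{\ge3}$ annihilate constants. If $v$ and its derivatives up to order two belong to $L^2(\gamma)$, then
\begin{align}
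P_k(x\cdot Dv)&=kP_kv+P_k\Delta v,\label{ou}\\
\|D^2v-\mathcal Mv\|^2&=\sum_{k\ge3}k(k-1)\|P_kv\|^2.\label{parseval}
\end{align}
The first identity holds because Hermite polynomials of degree $k$ are eigenfunctions of $\Delta-x\cdot D$ with eigenvalue $-k$. The second is Parseval's identity for the second derivatives.

\section{The sharp gradient estimate}

We first fix the notation for the Liouville theorem. Let $2<p<3$ and $0<\alpha<\sigma<1$. Let $h:\R^n\to\R^N$ be $p$-harmonic, with
\begin{equation}\label{growth}
|Dh(x)|\le C(1+|x|)^\alpha .
\end{equation}
For $r\ge1$, and with $F$ and $\Theta$ as in \eqref{nondiv}, set
$$h_r(x)=r^{-2}h(rx),\qquad F_r(x)=F(rx),\qquad\Theta_r(x)=\Theta(rx).$$
We split the Hessian into its Gaussian mean and a remainder:
$$D^2h_r=A(r)+R_r,\qquad A(r):=\mathcal Mh_r.$$
Summing \eqref{hess} over dyadic annuli and using \eqref{growth}, we obtain
\begin{equation}\label{decay}
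\|h_r\|+\|Dh_r\|+\|D^2h_r\|+\|F_r\|\le Cr^{\alpha-1}.
\end{equation}
This constant may depend on $n$ and $h$. It is used only to ensure that the integrals below converge.

For a real function $\varphi$ on $[1,\infty)$, let
$$\nm{\varphi}:=\left(\int_1^\infty\varphi(r)^2\,r^{1-2\sigma}\,dr\right)^{1/2}.$$
This norm is finite if $\varphi(r)=O(r^{\alpha-1})$, because $\alpha<\sigma$. A change of variables gives
\begin{equation}\label{shift}
\nm{\varphi(t\,\cdot)}\le t^{\sigma-1}\nm{\varphi}\qquad\text{for }t\ge1.
\end{equation}
Whenever an expression depending on $r$ appears inside $\nm{\cdot}$, the norm is taken in that variable.

\begin{lemma}[Control of the Hermite modes]\label{modes}
For every seminorm $g$ on $\mathbb S$,
\begin{equation}\label{mode2}
\nm{g(A(r))}\le\frac{\eps}{1-\sigma}\,\nm{g(\mathcal MF_r)}.
\end{equation}
Moreover,
\begin{equation}\label{mode3}
\nm{\,\|R_r\|\,}\le\frac{\sqrt6\,\eps}{2-\sigma}\,\nm{\,\|P_{\ge3}F_r\|\,}.
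\end{equation}
\end{lemma}

\begin{proof}
We have $r\partial_rh_r=x\cdot Dh_r-2h_r$ and $\Delta h_r=-\eps F_r$. By \eqref{ou},
$$\frac{d}{dr}\left(r^{2-k}P_kh_r\right)=-\eps\,r^{1-k}P_kF_r.$$
For $k\ge2$, \eqref{decay} shows that $r^{2-k}P_kh_r\to0$ as $r\to\infty$. Integrating from $r$ to infinity, we find
\begin{equation}\label{duhamel}
P_kh_r=\eps\int_1^\infty t^{1-k}P_kF_{rt}\,dt,\qquad k\ge2.
\end{equation}

For $k=2$, we differentiate twice in $x$ and apply $g$ to get
$$g(A(r))\le\eps\int_1^\infty g(\mathcal MF_{rt})\,\frac{dt}t.$$
Minkowski's inequality and \eqref{shift} give \eqref{mode2}, since $\int_1^\infty t^{\sigma-2}dt=1/(1-\sigma)$.

For $k\ge3$, the same two inequalities applied to \eqref{duhamel} give
$$\nm{\,\|P_kh_r\|\,}\le\frac{\eps}{k-1-\sigma}\,\nm{\,\|P_kF_r\|\,}.$$
We square, multiply by $k(k-1)$ and sum, using \eqref{parseval}. The quotient $k(k-1)/(k-1-\sigma)^2$ decreases with $k$, so its largest value is $6/(2-\sigma)^2$. This proves \eqref{mode3}.
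\end{proof}

In the scalar case, a multiple of the identity in $A(r)$ contributes only a constant to $F_r$, and constants do not appear in Lemma \ref{modes}. We therefore use the seminorm
\begin{equation}\label{gap}
g(A):=\tfrac12\left(\lambda_{\max}(A)-\lambda_{\min}(A)\right).
\end{equation}

\begin{lemma}\label{dual}
Let $N=1$ and let $g$ be given by \eqref{gap}. For every $v\in L^2(\gamma)$,
$$g(\mathcal Mv)\le\frac2\pi\|v\|_{L^\infty}\qquad\text{and}\qquad g(\mathcal Mv)^2+\|P_{\ge3}v\|^2\le\|v\|^2.$$
\end{lemma}

\begin{proof}
Let $e,e'$ be orthonormal eigenvectors of $\mathcal Mv$ for its largest and smallest eigenvalues. Then
$$g(\mathcal Mv)=\int v\,\psi\,d\gamma,\qquad\psi(x)=\frac{(x\cdot e)^2-(x\cdot e')^2}{2}=\frac{x\cdot(e+e')}{\sqrt2}\cdot\frac{x\cdot(e-e')}{\sqrt2}.$$
Thus $\psi$ is a product of two independent standard Gaussian variables. It follows that $\int|\psi|\,d\gamma=2/\pi$, $\|\psi\|=1$ and $\psi=P_2\psi$. The two claims are now H\"older's and Bessel's inequalities.
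\end{proof}

\begin{theorem}[Liouville theorem]\label{liouville}
Let $n\ge2$ and $2<p\le17/8$. Every $p$-harmonic function $h:\R^n\to\R$ satisfying \eqref{growth} with $\alpha=\alpha_p$ is affine.
\end{theorem}

\begin{proof}
Take $\sigma=1-0.87\,\eps$, so that $\alpha_p<\sigma<1$. With $g$ as in \eqref{gap}, set
$$G=\nm{g(A(r))},\qquad E=\nm{\,\|R_r\|\,}.$$
Both numbers are finite by \eqref{decay}. Let $c(r)$ be the average of the two extreme eigenvalues of $A(r)$, and write
$$F_r=c(r)+F^0_r+F^1_r,$$
where
$$F^0_r=\Theta_r\cdot A(r)\Theta_r-c(r),\qquad F^1_r=\Theta_r\cdot R_r\Theta_r.$$
Since $|\Theta_r|=1$, we have $|F^0_r|\le g(A(r))$ and $|F^1_r|\le|R_r|$ pointwise.

For $i=0,1$, put
$$a_i=\nm{g(\mathcal MF^i_r)},\qquad b_i=\nm{\,\|P_{\ge3}F^i_r\|\,}.$$
Lemma \ref{dual}, integrated in $r$, gives
\begin{equation}\label{ab}
a_0\le\frac2\pi G,\qquad a_0^2+b_0^2\le G^2,\qquad a_1^2+b_1^2\le E^2.
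\end{equation}
Because $\eps\le1/8$,
$$\frac{\sqrt6\,\eps}{2-\sigma}=\frac{\sqrt6\,\eps}{1+0.87\,\eps}\le\frac{\sqrt6}{8.87}<\frac7{25}.$$
Hence Lemma \ref{modes} yields
\begin{equation}\label{GE}
0.87\,G\le a_0+a_1,\qquad E\le\frac7{25}(b_0+b_1).
\end{equation}

The vector $(24/25,7/25)$ has unit length, so
$$\frac{24}{25}a_1+\frac7{25}b_1\le E.$$
The function $a\mapsto24a+7\sqrt{G^2-a^2}$ is nondecreasing on $[0,24G/25]$, and $2/\pi<24/25$. By \eqref{ab}, it follows that
$$24a_0+7b_0\le\left(\frac{48}\pi+7\sqrt{1-\frac4{\pi^2}}\,\right)G\le20.7\,G.$$
Multiply the first inequality in \eqref{GE} by $24$ and the second by $25$, and add. We obtain
$$20.88\,G+25E\le(24a_0+7b_0)+(24a_1+7b_1)\le20.7\,G+25E.$$
Therefore $G=0$. Then $b_0=0$, and \eqref{ab}--\eqref{GE} give $E\le\frac7{25}E$, so $E=0$.

Thus $R_r=0$ for almost every $r\ge1$, and $D^2h$ is constant. Since $Dh$ grows sublinearly, this constant is zero.
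\end{proof}

We now pass from the Liouville theorem to local estimates. For scalar equations, arguments of this kind appear in \cite{ATU2,MWZ1,MWZ2}. We give a proof that also covers systems, selecting the scales as in Serra's blow-up method \cite{Se}.

\begin{lemma}\label{transfer}
Let $p>2$, $0<\alpha<1$ and $n<q\le\infty$. Suppose that every $p$-harmonic map $\R^n\to\R^N$ satisfying \eqref{growth} is affine. Let $u$ be a weak solution of \eqref{eq} in $B_1$, and assume that either $f=0$ or $\alpha(p-1)\le1-n/q$. Then
\begin{equation}\label{estimate}
\|Du\|_{C^{0,\alpha}(B_{1/2})}\le C\left(\|Du\|_{L^p(B_1)}+\|f\|_{L^q(B_1)}^{1/(p-1)}\right),
\end{equation}
where $C$ depends only on $n,N,p,q,\alpha$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the class of solutions in $B_1$ with $|Du|\le1$ and $\|f\|_{L^q(B_1)}\le1$. In the first alternative of the statement, we also require $f=0$. Put
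$$\omega_u(r)=\sup_{B_r}|Du-Du(0)|.$$
By Lemma \ref{classical}, translation and scaling, it suffices to prove that $\omega_u(r)\le Cr^\alpha$ for all $u\in\mathcal U$ and $0<r\le1$.

Suppose this fails. Then the finite numbers
$$\theta_j=\sup\left\{r^{-\alpha}\omega_u(r):u\in\mathcal U,\ 1/j\le r\le1\right\}$$
tend to infinity. Choose $u_j\in\mathcal U$, with source $f_j$, and $r_j\in[1/j,1]$ such that
$$m_j:=\omega_{u_j}(r_j)\ge\tfrac12\theta_jr_j^\alpha.$$
Since $m_j\le2$, we have $r_j\to0$. Define
$$v_j(x)=\frac{u_j(r_jx)-u_j(0)-r_jDu_j(0)x}{r_jm_j},\qquad\xi_j=\frac{Du_j(0)}{m_j}.$$
Then $v_j(0)=0$ and
\begin{equation}\label{blow}
Dv_j(0)=0,\qquad\sup_{B_1}|Dv_j|=1,\qquad\sup_{B_R}|Dv_j|\le2R^\alpha\quad\text{for }1\le R\le1/r_j.
\end{equation}
The map $w_j(x)=\xi_jx+v_j(x)$ solves $-\Delta_pw_j=\tilde f_j$, where $\tilde f_j(x)=r_jm_j^{1-p}f_j(r_jx)$. Either $\tilde f_j=0$, or
$$\|\tilde f_j\|_{L^q(B_{1/r_j})}\le(2/\theta_j)^{p-1}\,r_j^{1-n/q-\alpha(p-1)}\longrightarrow0.$$
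After passing to a subsequence, there are two cases.

\smallskip
\emph{Case 1: $\xi_j\to\xi$.} By Lemma \ref{classical}, a subsequence of $v_j$ converges in $C^1_{\rm loc}(\R^n)$ to a map $v$. The map $\xi x+v(x)$ is $p$-harmonic and satisfies \eqref{growth}. Hence $v$ is affine, which is incompatible with the first two conditions in \eqref{blow}.

\smallskip
\emph{Case 2: $|\xi_j|\to\infty$ and $\hat\xi_j:=\xi_j/|\xi_j|\to\hat\xi$.} Let $\mathcal A(z)=|z|^{p-2}z$. Subtracting the constant $\mathcal A(\xi_j)$ from the flux, we obtain
$$-\dv(\mathbb B_jDv_j)=|\xi_j|^{2-p}\tilde f_j,\qquad\mathbb B_j=\int_0^1D\mathcal A\left(\hat\xi_j+s\,\frac{Dv_j}{|\xi_j|}\right)ds.$$
By \eqref{blow}, $Dv_j/|\xi_j|\to0$ locally uniformly. Lemma \ref{classical}, applied to $w_j/|\xi_j|$, bounds the same sequence in $C^{0,\eta}_{\rm loc}$. So, on each ball and for large $j$, the coefficients $\mathbb B_j$ are bounded in $C^{0,\eta}$. They converge uniformly to the constant positive definite tensor $D\mathcal A(\hat\xi)$.

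The Schauder estimates for linear systems in divergence form \cite[Chapter 5]{GM} show that a subsequence of $v_j$ converges in $C^1_{\rm loc}(\R^n)$. The limit is an entire solution of an elliptic system with constant coefficients, and its gradient grows sublinearly. It is therefore affine, again contradicting \eqref{blow}.
\end{proof}

\begin{theorem}\label{main}
Let $n\ge2$, $N=1$ and $2<p\le17/8$.
\begin{enumerate}
\item[(i)] Every $p$-harmonic function in $B_1$ satisfies \eqref{estimate} with $\alpha=1-\frac78(p-2)$.
\item[(ii)] If $f\in L^q(B_1)$, with $n<q\le\infty$, every weak solution of \eqref{eq} in $B_1$ satisfies \eqref{estimate} with
$$\alpha=\frac1{p-1}\left(1-\frac nq\right).$$
This exponent cannot be improved.
\end{enumerate}
In particular, the $C^{p'}$ conjecture holds in every dimension for $2<p\le17/8$.
\end{theorem}

\begin{proof}
Since $\eps<1/7$, we have
$$1-\frac1{p-1}=\frac{\eps}{1+\eps}>\frac78\,\eps,$$
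which is the inequality in \eqref{alpha}. Theorem \ref{liouville} thus provides the hypothesis of Lemma \ref{transfer} for both exponents, and the estimates follow.

To see that (ii) is sharp, observe that $\Delta_p|x|^{1+a}$ is a constant multiple of $|x|^{a(p-1)-1}$. This function belongs to $L^q(B_1)$ whenever $a(p-1)>1-n/q$. For $a<1$, the gradient of $|x|^{1+a}$ is H\"older continuous with exponent $a$ and with no larger one.
\end{proof}

\section{Systems, evolution equations and beyond}

Lemmas \ref{modes} and \ref{transfer} hold for any number of components. What changes for systems is that multiples of the identity in $A(r)$ can no longer be discarded, so the seminorm \eqref{gap} must be replaced. For $A\in\mathbb S$, define the norm
\begin{equation}\label{gsys}
g_*(A):=\max\Big(|A(e_1,e_1)|^2+\frac23\sum_{j\ge2}|A(e_1,e_j)|^2\Big)^{1/2},
\end{equation}
where the maximum is over all orthonormal bases $e_1,\dots,e_n$ of $\R^n$.

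\begin{lemma}\label{sysone}
If $|\Theta|=1$, then $|T_\Theta A|\le g_*(A)$.
\end{lemma}

\begin{proof}
We may assume $g_*(A)=1$. Write $T_\Theta A=\Theta b$, where $b\in\R^n$ is defined by $b\cdot e=\Theta:A(e,\cdot)$. For every unit vector $e$, we have $|A(e,\cdot)|^2\le3/2$. Hence $|b|^2\le3/2$.

Let $\Theta=\sum_ls_l\,\zeta_l\otimes e_l$ be a singular value decomposition, with $s_1\ge s_2\ge\dots\ge0$ and $\sum_l s_l^2=1$. Set $s_2=0$ if there is only one term, and put $t=s_1^2$. The Cauchy--Schwarz inequality gives
$$(b\cdot e_1)^2=\Big(\sum_ls_l\,\zeta_l\cdot A(e_1,e_l)\Big)^2\le t+\frac32(1-t)=\frac{3-t}2.$$
Since $s_2^2\le\min\{t,1-t\}$, we conclude that
$$|\Theta b|^2\le(t-s_2^2)(b\cdot e_1)^2+s_2^2|b|^2\le\frac{3t}2-\frac t2(t-s_2^2)\le2t-t^2\le1.\qedhere$$
\end{proof}

\begin{lemma}\label{systwo}
For every $v\in L^2(\gamma;\R^N)$,
$$g_*(\mathcal Mv)\le0.988\,\|v\|_{L^\infty}\qquad\text{and}\qquad g_*(\mathcal Mv)\le\sqrt2\,\|v\|.$$
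\end{lemma}

\begin{proof}
Use coordinates in a basis that attains the maximum in \eqref{gsys}. There are vectors $\zeta_j\in\R^N$, with $\sum_j|\zeta_j|^2=1$, such that
$$g_*(\mathcal Mv)=\int v\cdot\psi\,d\gamma,\qquad\psi(x)=(x_1^2-1)\,\zeta_1+\sqrt{\tfrac23}\;x_1\sum_{j\ge2}x_j\zeta_j.$$
Put $y=x_1^2$ and $c=|\zeta_1|^2$. The mean of $|\psi|^2$ in the variables $x_2,\dots,x_n$ is
$$c\,(y-1)^2+\tfrac23(1-c)\,y.$$
In particular $\|\psi\|^2\le2$, which proves the second inequality.

For the first, let $\omega=\max\{|y-1|,1/3\}$. The variable $y$ has the decreasing density $\rho(y)=e^{-y/2}/\sqrt{2\pi y}$ on $(0,\infty)$, and
$$\int\frac{(y-1)^2}{\omega}\,d\gamma\le\int|y-1|\,d\gamma=\frac4{\sqrt{2\pi e}}<0.968.$$
Since $\omega-|y-1|$ is supported in $[2/3,4/3]$ and has Lebesgue integral $1/9$,
$$\int\omega\,d\gamma\le0.968+\frac{\rho(2/3)}9<1.007.$$
Next, $y\rho(y)\le1/\sqrt{2\pi e}<0.242$ for all $y$. For $y\ge3$, we have $\omega\ge2$ and $y\rho(y)\le ye^{-y/2}/\sqrt{6\pi}$. Splitting the integral at $y=3$ gives
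$$\int\frac y\omega\,d\gamma\le0.242\,(\log3+2+\log6)+\frac{5e^{-3/2}}{\sqrt{6\pi}}<1.45.$$
As $\frac23\cdot1.45<0.968$, it follows that $\int|\psi|^2\omega^{-1}d\gamma\le0.968$. Therefore
$$\left(\int|\psi|\,d\gamma\right)^2\le\int\omega\,d\gamma\int\frac{|\psi|^2}{\omega}\,d\gamma\le1.007\cdot0.968<0.988^2.\qedhere$$
\end{proof}

\begin{theorem}\label{systems}
Let $n\ge2$, $N\ge1$ and $2<p\le2.002$. Every $p$-harmonic map $B_1\to\R^N$ satisfies \eqref{estimate} with $\alpha=1-0.997(p-2)$. The conclusion of Theorem \ref{main}(ii) holds for the system \eqref{eq}. In particular, its solutions are locally of class $C^{1,\frac1{p-1}}$ when $f$ is bounded.
\end{theorem}

\begin{proof}
Let $h$ be an entire $p$-harmonic map satisfying \eqref{growth} with $\alpha=1-0.997\,\eps$. Take $\sigma=1-0.996\,\eps$, and set
$$G=\nm{g_*(A(r))},\qquad E=\nm{\,\|R_r\|\,}.$$
We have $F_r=T_{\Theta_r}A(r)+T_{\Theta_r}R_r$. The first term is bounded pointwise by $g_*(A(r))$, by Lemma \ref{sysone}, and the second by $|R_r|$. Lemmas \ref{modes} and \ref{systwo} give
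$$0.996\,G\le0.988\,G+\sqrt2\,E,\qquad E\le\sqrt6\,\eps\,(G+E)\le\frac{G+E}{200}.$$
The second inequality says that $E\le G/199$. Since $\sqrt2/199<0.008$, the first forces $G=0$. Hence $E=0$, and $h$ is affine.

Finally, $\eps/(1+\eps)>0.997\,\eps$, so $\alpha>1/(p-1)$. Both estimates follow from Lemma \ref{transfer}. The scalar examples, placed in one component, show that the exponent in (ii) remains sharp.
\end{proof}

We return to the scalar evolution equation studied in \cite{TU}. Lee, Lian, Yun and Zhang \cite{LLYZ} proved that, for $p>2$, bounded solutions of $u_t=\Delta_pu$ have $u_t\in L^\infty_{\rm loc}$. Here weak and viscosity solutions coincide \cite{JLM}. They also observed that this bound links the optimal parabolic regularity to the elliptic conjecture. Their argument and Theorem \ref{main} give the following result.

\begin{corollary}
Let $n\ge2$ and $2<p\le17/8$. Let $u$ be a bounded weak solution of $u_t=\Delta_pu$ in $B_1\times(-1,0)$. For every compact subset $K$, there is a constant $C$ such that
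$$|Du(x,t)-Du(y,s)|\le C\left(|x-y|^{\frac1{p-1}}+|t-s|^{\frac1p}\right)\qquad\text{for }(x,t),(y,s)\in K.$$
The exponent in space is optimal.
\end{corollary}

\begin{proof}
The gradient is continuous by \cite{DF}. For almost every $t$, the function $u(\cdot,t)$ solves \eqref{eq} with the locally bounded source $-u_t(\cdot,t)$. Theorem \ref{main}(ii) gives the estimate in space for these times, and continuity extends it to all times.

Now apply Taylor's formula to $u(\cdot,t)-u(\cdot,s)$ on a small ball of radius $\varrho$. This gives
$$|Du(x,t)-Du(x,s)|\le C\left(\varrho^{\frac1{p-1}}+\frac{|t-s|}{\varrho}\right).$$
The choice $\varrho=|t-s|^{(p-1)/p}$ proves the estimate in time. The solution $\frac{p-1}p|x|^{p/(p-1)}+nt$ shows that the spatial exponent cannot be increased.
\end{proof}

The proof of Theorem \ref{liouville} uses only that $\Theta$ is measurable and has unit length. It never uses that $\Theta$ is the direction of the gradient. For this reason we do not expect the method, in its present form, to reach large values of $p$. The conjecture in the whole range $p>2$, for $n\ge3$, remains open.

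\end{document}
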